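# Doubly exponentially many associated primes of powers of primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over every field there are prime ideals, generated by quadrics, whose second and all higher powers have a number of embedded primes that is doubly exponential in the number of variables. This order of growth is optimal. We also improve the general lower and upper bounds on Castelnuovo–Mumford regularity.

*Keywords and phrases:* primary decomposition, powers of ideals, Castelnuovo–Mumford regularity, Mayr–Meyer ideals.

This paper starts from a theorem of Kim and Swanson [10], who found prime ideals in $n$ variables whose squares have on the order of $3^{n/3}$ embedded primes. Rissner and Swanson [18] later reached the order $3^{n/2}$ with cubes of non-prime monomial ideals. These numbers are singly exponential, whereas the ideals of Mayr and Meyer [14] show that other measures of complexity can be doubly exponential. Swanson [19], following a question of Bayer, Huneke and Stillman, studied the embedded primes of the Mayr–Meyer ideals, but left open whether there are doubly exponentially many. We are not aware of an earlier family of ideals, generated in bounded degree, that has been shown to have that many associated primes.

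We prove that powers of primes can have that many. Let $1<\beta<3^{1/3}$. For all large $n$, all $d\ge2$ and every field, Theorem 5.1 gives a homogeneous prime ideal $P$ in $n$ variables, generated in degrees at most $d$, such that every $P^e$ with $e\ge2$ has at least $d^{\beta^n}$ embedded primes.

The known upper bounds have $2$ in place of $\beta$. A homogeneous ideal generated in degrees at most $d$ has regularity at most $(2d)^{2^{n-2}}$, by Galligo and Giusti in characteristic zero (see [3]) and by Caviglia and Sbarra [6] in general. Caviglia and De Stefani [5] sharpened this, and Liang [12] deduced a bound of $2d^{2^{c-1}}$ for the arithmetic degree in height $c$, and so for the number of associated primes of height $c$. The best lower bound for regularity that we know of, roughly $d^{2^{n/2}}$, is due to Yap [20]. In Theorem 4.5 we bound both the regularity and the number of associated primes by $(90d)^{\phi^n}$, where $\phi=(1+\sqrt5)/2$. For both invariants the optimal base therefore lies between $3^{1/3}=1.442\ldots$ and $\phi=1.618\ldots$, so it is neither $\sqrt2$ nor $2$. We do not determine it exactly.

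Ananyan and Hochster [1] proved that there is a bound $E(m,d)$ on the number of associated primes of an ideal with $m$ generators of degrees at most $d$. The lower bound in [10] is $3^{\sqrt{2m}-1}$. Corollary 5.3 raises it to $2^{2^{c_dm^d}}$ for large $m$, with $c_d>0$. The power $m^d$ is optimal if a conjecture of Ananyan and Hochster on projective dimension holds.

Section 1 introduces two operations on presentations of modules, cubing and sharing. Section 2 packs the resulting modules into ideals with few generators, and Section 3 transfers the associated primes of any such ideal to the powers of a prime. Section 4, which is independent of the first three, proves the upper bounds. Section 5 contains the main results.

Throughout, $k$ is a field, and polynomial rings have finitely many variables over $k$.

## 1. Power relations, cubing, sharing

In this section we imitate relations of very large degree by relations of small degree in more variables. The plan of iterating such a step, and of using selector variables to make one step serve several purposes, comes from Mayr and Meyer [14]. Yap [20] squares an exponent at the cost of two variables. We cube it at the cost of three.

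**Lemma 1.1.** *Let $A\subseteq A'$ be Noetherian rings, $M'$ a finitely generated $A'$-module, and $M$ an $A$-submodule of $M'$. Then $|\operatorname{Ass}_AM|\le|\operatorname{Ass}_{A'}M'|$.*

*Proof.* Let $\mathfrak p=\operatorname{ann}_A(m)$ be prime, with $m\in M$. Then $\mathfrak p$ is the intersection of the contractions of the minimal primes of $\operatorname{ann}_{A'}(m)$, so it equals one of these contractions. These minimal primes are associated to $M'$. ∎

**Definition 1.2.** A **power presentation** $\mathcal P$ over a ring $A$ consists of a free $A$-module $G$ with a finite basis, finitely many elements of $G$ called **ordinary relations**, and triples $(a_i,s_i,f_i)\in A\times G\times G$ for $i=1,\dots,\nu$. For $N\ge1$, the module $\mathcal P(N)$ is the quotient of $G$ by the ordinary relations and by the **power relations** $f_i=a_i^Ns_i$.

The data of $\mathcal P$ do not depend on $N$. Our starting point is a truncated form of an example of Katzman [9].

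**Example 1.3.** Let $\mathcal P_0$ be the power presentation over $k[t,x,y,u,v]$, with one basis element, one ordinary relation and two power relations, for which
$$\mathcal P_0(N)=k[t,x,y,u,v]/\big((xv-yu)(xv-tyu),\ u^N,\ v^N\big).$$
We claim that $\mathcal P_0(N)$ has at least $N/2-1$ associated primes.

Grade by the exponent vector of $x,y,u,v$ modulo $\mathbb Z(1,-1,-1,1)$. For $2\le s\le N$, one graded component is spanned over $k[t]$ by the monomials $m_i=x^iy^{s-i}u^{N-i}v^{N-s+i}$, $0\le i\le s$. Its relations are
$$m_0=m_s=0,\qquad m_{i+1}-(1+t)m_i+tm_{i-1}=0\quad(0<i<s).$$
So this component is $k[t]/(1+t+\dots+t^{s-1})$. If $s\ne0$ in $k$, the minimal polynomial of a primitive $s$th root of unity generates an associated prime of it. There are at least $N/2-1$ such $s$, and they give distinct primes. Lemma 1.1 proves the claim.

**Definition 1.4.** Let $\mathcal P$ be as in Definition 1.2. Both of the following operations adjoin new variables, keep the basis elements and the ordinary relations, and discard the old power relations.

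(1) The **cubing** of $\mathcal P$ is defined over $A[x,y,z]$. For each $i$ it has new basis elements $q_i,g_i$ and five power relations
$$xq_i=a_i^N(zq_i),\quad g_i=z^Nq_i,\quad yg_i=x^N(zq_i),\quad s_i=z^Ng_i,\quad f_i=y^Ng_i.$$

(2) The **sharing** of $\mathcal P$ is defined over $A[x,z,u,v]$. It has new basis elements $q,g,h$ and two power relations $g=z^Nq$, $h=x^Nq$. With $c_i=u^{i-1}v^{\nu-i}$, it has for each $i$ the new ordinary relations
$$c_i(x-a_iz)q=0,\qquad s_i=c_ig,\qquad f_i=c_ih.$$

The chain of equations in (1) is modeled on the standard examples for the effective Nullstellensatz [11].

**Lemma 1.5.** *Let $\mathcal P'$ be the cubing and $\mathcal P''$ the sharing of $\mathcal P$. As $A$-modules, $\mathcal P(N^3)$ is a direct summand of $\mathcal P'(N)$, and $\mathcal P(N)$ is a direct summand of $\mathcal P''(N)$.*

*Proof.* Let $E$ be the quotient of $G$ by the ordinary relations of $\mathcal P$.

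Grade $\mathcal P'(N)$ by giving $A$ and the $q_i$ degree $0$, the variables $x,y,z$ degree $1$, the $g_i$ degree $N$, and $E$ degree $2N$. The first three relations make $q_i$ the generator of a copy of
$$C_i=A[x,y,z]/(x-a_i^Nz,\ yz^N-x^Nz)=A[y',z]/(y'z^N),\qquad y'=y-a_i^{N^2}z.$$
The $A$-module $(C_i)_{2N}$ is free on $z^{2N}$ and the elements $(y')^{2N-j}z^j$ with $0\le j<N$. In it, $y^Nz^N=a_i^{N^3}z^{2N}$. Hence $\mathcal P'(N)_{2N}$ is the quotient of $E\oplus\bigoplus_i(C_i)_{2N}q_i$ by the relations $s_i=z^{2N}q_i$ and $f_i=a_i^{N^3}z^{2N}q_i$. This is the direct sum of $\mathcal P(N^3)$ and a free module.

Grade $\mathcal P''(N)$ by giving $A$ and $q$ degree $(0,0)$, the variables $x,z$ degree $(1,0)$, the variables $u,v$ degree $(0,1)$, the elements $g,h$ degree $(N,0)$, and $E$ degree $(N,\nu-1)$. The component of degree $(N,\nu-1)$ is the quotient of
$$E\oplus\bigoplus_i\big(A[x,z]/(x-a_iz)\big)_N\,c_iq=E\oplus\bigoplus_iA\,z^Nc_iq$$
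by the relations $s_i=z^Nc_iq$ and $f_i=a_i^Nz^Nc_iq$. This is $\mathcal P(N)$. ∎

Cubing multiplies the number of power relations by five, and sharing brings it back to two.

**Proposition 1.6.** *For each $b\ge1$ there is an integer $w=w(b)\ge2$ with the following property. For every field $k$ and all $d\ge2$, $r\ge1$, there is a square matrix $\varphi$ of size at most $wr$, over a polynomial ring in $5+(3b+4)r$ variables, such that:*

1. *$\varphi_{ij}=0$ whenever $|i-j|>w$;*
2. *two entries have degree $d$, and all others have degree at most $1$;*
3. *$\operatorname{coker}\varphi$ has at least $\frac12d^{3^{br}}-1$ associated primes.*

*Proof.* A *round* consists of $b$ cubings followed by one sharing. It adds $3b+4$ variables. Let $\mathcal P_r$ be obtained from $\mathcal P_0$, which we count as round $0$, by $r$ rounds. By Lemma 1.5, $\mathcal P_0(d^{3^{br}})$ is a direct summand of $\mathcal P_r(d)$ over the original ring. By Example 1.3 and Lemma 1.1, $\mathcal P_r(d)$ has at least as many associated primes as stated in (3).

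Each round starts with two power relations, and they involve only basis elements of the preceding round. In every power relation that occurs, $a_i$ is a variable, and each of $s_i,f_i$ is zero, a basis element, or a variable times a basis element. So each round introduces boundedly many basis elements and ordinary relations. These relations have bounded degree and boundedly many terms, and they involve only basis elements of that round and the preceding one. All bounds depend on $b$ alone.

If an ordinary relation has a term $x_1x_2\cdots x_j\epsilon$, with $\epsilon$ a basis element and $j\ge2$, add to its round a basis element $\epsilon'$ and the relation $\epsilon'=x_1\epsilon$, and rewrite the term as $x_2\cdots x_j\epsilon'$. After boundedly many such steps per round, all coefficients of ordinary relations have degree at most $1$. Assign the two power relations of $\mathcal P_r(d)$ to round $r$.

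Finally, add free basis elements and zero relations so that every round has exactly $c$ basis elements and $c$ relations, with $c$ depending only on $b$. No associated prime is lost. Order the rows and columns by rounds, and take $w=2c$. ∎

## 2. Packing

Packing turns a module into an ideal. Its first step uses the socle of a complete intersection to read off coefficients, as in McCullough [15]; see also [16] for three-generated ideals with large regularity. Its second step lowers the degrees by the method of Paterson and Stockmeyer [17] for evaluating polynomials with few multiplications.

**Lemma 2.1.** *Let $\varphi=(\varphi_{ij})_{0\le i,j\le D}$ be a matrix over $A$, and let*
$$G=\sum_{i,j}\varphi_{ij}\,u^iv^{D-i}y^jz^{D-j}.$$
*Then $\operatorname{coker}\varphi$ is an $A$-module direct summand of $A[u,v,y,z]/(y^{D+1},z^{D+1},G)$.*

*Proof.* Consider the component of degree $D$ in $u,v$ and degree $2D$ in $y,z$. Modulo $y^{D+1}$ and $z^{D+1}$, it is free on the elements $\epsilon_i=u^iv^{D-i}y^Dz^D$. The multiples of $G$ in it are spanned by the elements $y^{D-j}z^jG=\sum_i\varphi_{ij}\epsilon_i$. ∎

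To **abbreviate** a polynomial $q$ in an ideal means to adjoin a variable $T$ and a generator $T-q$, after which $T$ may be written for $q$. This does not change the quotient ring.

**Theorem 2.2.** *For each $b\ge1$ there is a constant $C=C(b)$ with the following property. Let $w=w(b)$, and let $2\le h\le d$, $p\ge2$, $r\ge1$ be integers with $wr\le p^h$. Over every field there is an ideal, generated by at most $Chp$ forms of degree $d$ in at most $(3b+4)r+Chp$ variables, with at least $\frac12d^{3^{br}}-1$ associated primes.*

*Proof.* Take $\varphi$ from Proposition 1.6, and append zero rows and columns to reach the size $D+1=p^h+w$. By Lemmas 2.1 and 1.1, the ideal $(y^{D+1},z^{D+1},G)$ has enough associated primes. Abbreviate the two entries of degree $d$, so that all entries have degree at most $1$.

Set $X=uy$ and $Y=vz$. For $0\le\delta\le w$ and $0\le i<p^h$, set
$$\ell_{\delta,i}=\varphi_{i,i+\delta},\quad \ell_{-\delta,i}=\varphi_{i+\delta,i},\quad \mu_\delta=(vy)^\delta Y^{w-\delta},\quad \mu_{-\delta}=(uz)^\delta Y^{w-\delta}.$$
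Collecting the terms of $G$ along diagonals gives
$$G=\sum_{\delta=-w}^w\mu_\delta G_\delta,\qquad G_\delta=\sum_{i<p^h}\ell_{\delta,i}X^iY^{p^h-1-i}.$$

Using $O_b(hp)$ abbreviations of products of two variables, we obtain variables that stand for $y^{D+1}$, for $z^{D+1}$, for the $\mu_\delta$, and for the monomials
$$m_{j,c}=X^{cp^j}Y^{(p-1-c)p^j}\qquad(0\le j<h,\ 0\le c<p).$$
If $i_0,\dots,i_{h-1}$ are the digits of $i$ in base $p$, then $X^iY^{p^h-1-i}=\prod_jm_{j,i_j}$. Therefore
$$G_\delta=\sum_{c<p}m_{0,c}\,G_{\delta,c},\qquad G_{\delta,c}=\sum_{i:\ i_0=c}\ell_{\delta,i}\prod_{j=1}^{h-1}m_{j,i_j}.$$
In the variables now available, each $G_{\delta,c}$ has degree at most $h$. Abbreviate these $(2w+1)p$ polynomials, and then the $G_\delta$, which have become quadrics. Now $G$ is a quadric as well. The resulting ideal $J$ has $O_b(hp)$ generators, all of degree at most $d$.

Homogenize each generator to degree exactly $d$ with a new variable $x_0$. After $x_0$ is inverted, the new quotient ring becomes a Laurent polynomial ring over the quotient by $J$. So the new ideal has at least as many associated primes as $J$. ∎

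## 3. From ideals to powers of primes

This section shows that the associated primes of an arbitrary ideal reappear in all higher powers of a prime, with no increase in the degrees of the generators. It rests on a classical fact about $3\times3$ minors and the square of the ideal of $2\times2$ minors; compare [4, Section 10].

**Theorem 3.1.** *Let $A$ be a polynomial ring, and let $I=(f_1,\dots,f_m)$ be generated by forms of degree $d\ge2$. There is a polynomial ring $R$ over $A$ in $7m+15$ more variables, and a prime ideal $P\subseteq R$ of height $5m+8$, such that:*

1. *$P$ is generated by forms of degrees $2$ and $d$, and $R/P$ is Cohen–Macaulay;*
2. *there are $|\operatorname{Ass}(A/I)|$ primes that are embedded primes of $P^e$ for every $e\ge2$.*

*Proof.* Let $Y=(y_{ij})$ be a $3\times(2m+5)$ matrix of variables, $Q$ the ideal of its $2\times2$ minors, and $R=A[Y,v_1,\dots,v_m]$. Set
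$$\theta_s=y_{1,s+3}+y_{2,s+4}+y_{3,s+5}\qquad(1\le s\le2m),$$
$$a_i=\theta_{2i-1}^{d-1},\qquad b_i=\theta_{2i}^d+f_i,\qquad g_i=a_iv_i-b_i,\qquad P=Q+(g_1,\dots,g_m).$$

The ring $k[Y]/Q$ is a Cohen–Macaulay domain [4]. It is the coordinate ring of $\mathbb P^2\times\mathbb P^{2m+4}$, and $Q$ has height $4m+8$. Over each point of $\mathbb P^2$, the $\theta_s$ become linear forms in echelon form. So they cut out a set of codimension $2m$, and they form a regular sequence on $k[Y]/Q$.

Let $D_i=A[Y,v_1,\dots,v_i]/(Q,g_1,\dots,g_i)$. The variables of $A$, followed by $a_1,b_1,\dots,a_m,b_m$, form a regular sequence on the domain $D_0$. Regular sequences of forms of positive degree can be permuted, so $a_1,b_1,\dots,a_m,b_m$ is regular on $D_0$. It follows that
$$v_1,\dots,v_i,\ g_1,\dots,g_i,\ a_{i+1},b_{i+1}$$
is regular on $D_0[v_1,\dots,v_i]$. Permuting again, $a_{i+1},b_{i+1}$ is regular on $D_i$. If $a,b$ is a regular sequence in a domain $D$, then $D[v]/(av-b)$ is a domain [10, Lemma 1.3]. By induction, $D_m=R/P$ is a domain. The $g_i$ form a regular sequence modulo $Q$, which gives the height and (1).

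Let $\Delta$ be the determinant of the first three columns of $Y$, and let $C_1,C_2,C_3$ be the cofactors of its third row. Then $\sum_cC_cy_{3c}=\Delta$ and $\sum_cC_cy_{1c}=0$. So for every $j$,
$$y_{1j}\Delta=\sum_{c=1}^3C_c\,(y_{1j}y_{3c}-y_{3j}y_{1c})\in Q^2.$$
By symmetry in the rows, $(Y)\Delta\subseteq Q^2$, where $(Y)$ is the ideal of all entries. Let $\omega=C_1^{e-2}\Delta\in P^{e-1}$. We claim that
$$P^e:\omega=IR+(Y).$$
The left side contains $(Y)$ and the $g_i$, hence also the $f_i$. For the other inclusion, it suffices to consider $c\in A[v_1,\dots,v_m]$ with $c\omega\in P^e$. Reduce modulo $I$ and modulo the $y_{ij}$ with $j>3$. The $g_i$ become zero, so elements of $P^e$ retain only terms of degree at least $2e$ in $Y$. But $\omega$ remains a nonzero form of degree $2e-1$ in $Y$ with coefficients in $k$. So $c\in IR$, which proves the claim.

Thus $(A/I)[v_1,\dots,v_m]$ embeds in $R/P^e$, and $\mathfrak pR+(Y)$ is associated to $P^e$ for every $\mathfrak p\in\operatorname{Ass}(A/I)$. These primes contain variables, so they differ from $P$. ∎

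## 4. Special hyperplane sections and upper bounds

The usual bounds on regularity are proved by induction with general hyperplane sections [3, 6]. We use special hyperplane sections as well. This bounds the regularity in $n$ variables essentially by a length in $n-2$ variables instead of $n-1$, and so leads to the Fibonacci recursion.

**Set-up.** Until Theorem 4.5, $k$ is algebraically closed and $d\ge2$ is fixed. Let $\mathcal C_n$ be the class of modules $M=S/I$, where $S$ is a standard graded polynomial ring in $n$ variables and $I$ is a proper ideal generated by forms of degrees at most $d$. If $M\in\mathcal C_n$, then $M/xM\in\mathcal C_{n-1}$ for *every* nonzero linear form $x$.

We write $\ell$ for length and $e_j$ for multiplicity in dimension $j$, with $e_0=\ell$. Let $U_j(M)$ be the largest submodule of $M$ of dimension at most $j$, and let $H(M)=U_0(M)$. A linear form $x$ that lies in no associated prime of $M$ of dimension greater than $j$ is a non-zerodivisor on $M/U_j(M)$. For such $x$,
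$$0:_Mx\subseteq U_j(M)\qquad\text{and}\qquad U_j(M)/xU_j(M)\hookrightarrow M/xM.\tag{$*$}$$
A nonzero linear form $z$ that satisfies this condition for $j=0$ is called *filter-regular*. For such $z$, [7, Proposition 20.20] gives
$$\operatorname{reg}M=\max\{\operatorname{reg}(0:_Mz),\ \operatorname{reg}(M/zM)\}.$$
Define
$$\lambda_n=\sup_{M\in\mathcal C_n}\ell(H(M)),\qquad r_n=\sup_{M\in\mathcal C_n}\max\{d,\ 1+\operatorname{reg}M\}.$$
These numbers are finite, with $\lambda_0=1$, $r_1=d$ and $r_2\le2d$ (see [6]). The first lemma is standard.

**Lemma 4.1.** *Let $M=S/I\in\mathcal C_n$ with $n\ge1$.*

1. *$\dim_kH(M)_t\le\lambda_{n-1}$ for all $t$. Hence $\lambda_n\le r_n\lambda_{n-1}$.*
2. *$e_j(U_j(M))\le\lambda_{n-j}$ for $0\le j\le n$.*
3. *The number of associated primes of $M$ of height $c$ is at most $\lambda_c$, and at most $(1+\operatorname{reg}M)^c$.*

*Proof.* Let $z$ be filter-regular and $H=H(M)$. By $(*)$, $\dim_kH_t\le\ell(H/zH)\le\lambda_{n-1}$. Since $H$ lives in degrees $0,\dots,\operatorname{reg}M$, (1) follows.

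For $j\ge1$ and $U=U_j(M)$, $(*)$ gives
$$e_j(U)\le e_{j-1}(U/zU)\le e_{j-1}(U_{j-1}(M/zM)).$$
Repeating this, $e_j(U)\le\ell(H(M'))$ for some $M'\in\mathcal C_{n-j}$ with $\operatorname{reg}M'\le\operatorname{reg}M$. This length is at most $\lambda_{n-j}$, and at most $(1+\operatorname{reg}M)^{n-j}$. Each associated prime of dimension $j$ contributes at least $1$ to $e_j(U)$. ∎

The next lemma is in the spirit of Green's hyperplane restriction theorem [8].

**Lemma 4.2.** *Let $T$ be a module of finite length over $k[y_1,\dots,y_m]$ that is annihilated by a power of $\mathfrak n=(y_1,\dots,y_m)$. For a general linear form $x$, the module $K=0:_Tx$ satisfies $\sum_{j\ge1}\ell(\mathfrak n^jK)\le m^2\ell(T)$.*

*Proof.* Let $L$ be the $k$-dual of $T$, so that $L/xL$ is dual to $K$. Choose $x$ in the dense open set on which all of the finitely many functions $x\mapsto\ell(L/(x,y_i^j)L)$ are minimal. Fix $y=y_i$, and let $c_j$ be the length of $y^j(L/xL)/y^{j+1}(L/xL)$.

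For all but finitely many $\gamma\in k$, the form $x+\gamma y$ gives the same numbers $c_j$. Take such forms $x_0,\dots,x_j$ with distinct $\gamma$, and let $\mathfrak a=(x,y)$. The natural map
$$\mathfrak a^jL/\mathfrak a^{j+1}L\longrightarrow\bigoplus_{s=0}^j\ y^j(L/x_sL)\big/y^{j+1}(L/x_sL)$$
is surjective. Indeed, $\prod_{s'\ne s}x_{s'}$ is congruent to a nonzero scalar times $y^j$ modulo $x_s$, and to zero modulo the other forms. Therefore
$$\sum_{j\ge0}\ell(y^jK)=\sum_{j\ge0}\ell\big(y^j(L/xL)\big)=\sum_{j\ge0}(j+1)c_j\le\ell(T).$$
The lemma follows because $\mathfrak n^j\subseteq(y_1^{\lceil j/m\rceil},\dots,y_m^{\lceil j/m\rceil})$. ∎

**Proposition 4.3.** *Let $n\ge2$, $M=S/I\in\mathcal C_n$ and $H=H(M)$.*

1. *If a nonzero linear form $x$ lies in no associated prime of $M$ of dimension at least $2$, then $(H/xH)_t=0$ for $t>r_{n-1}+\lambda_{n-2}$.*
2. *Every nonzero $x$ in a general two-dimensional subspace of $S_1$ satisfies $\ell(H/xH)\le n^2\lambda_{n-1}+r_{n-1}\lambda_{n-2}$.*

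*Proof.* Let $x$ be as in (1), let $U=U_1(M)$, and let $N=0:_Mx\subseteq U$. Fix a filter-regular $z$. Let $O=(S_z)_0$, a polynomial ring in $n-1$ variables, and let
$$T=(U_z)_0,\qquad K=0:_T(x/z)=(N_z)_0.$$
By $(*)$ and Lemma 4.1(2), applied to $M$ and to $M/xM$,
$$\ell(T)=e_1(U)\le\lambda_{n-1},\qquad \ell(K)=\ell(T/(x/z)T)=e_1(U/xU)\le\lambda_{n-2}.$$

Let $K_t=z^{-t}N_t\subseteq K$. The snake lemma gives an exact sequence
$$N_t\to(0:_{U/H}x)_t\to(H/xH)_{t+1}\to(U/xU)_{t+1}.$$
Division by $z^t$ embeds the second term in $K$. By $(*)$, the image of the last map embeds in $H(M/xM)$. So
$$\dim_k(H/xH)_{t+1}\le\dim_kH(M/xM)_{t+1}+\ell(K/K_t),\tag{$**$}$$
where the last summand may be omitted for $t=-1$.

Put $\rho=r_{n-1}$, and let $f_1,\dots,f_s$ be forms of degrees at most $d\le\rho$ that generate $I$. The ideal $I+(x)$ has regularity $1+\operatorname{reg}(M/xM)\le\rho$. So the syzygies of $f_1,\dots,f_s,x$ are generated in degrees at most $\rho+1$. Their last coordinates generate $I:x$, so $N$ is generated in degrees at most $\rho$. Hence
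$$K_{\rho+j}=O_{\le j}K_\rho\qquad(j\ge0).$$
This chain increases strictly until it reaches $K$, so $K_t=K$ for $t\ge\rho+\lambda_{n-2}$. Since $H(M/xM)$ vanishes in degrees at least $\rho$, $(**)$ proves (1).

Now assume in addition that $x$ lies in at most one associated prime $\mathfrak p$ of dimension $1$, and in that case is general in the hyperplane $\mathfrak p_1\subseteq S_1$. All linear forms excluded so far lie in a closed cone of codimension at least $2$ in $S_1$. A general two-dimensional subspace meets this cone only in $0$. So it suffices to prove the bound in (2) for such $x$.

If there is no such $\mathfrak p$, then $K=0$. Otherwise a basis of $z^{-1}\mathfrak p_1$ is a system of variables for $O$. It generates a maximal ideal $\mathfrak n$, and $K$ lies in the summand $T_{\mathfrak n}$ of $T$. For $j\ge1$ we have $K=K_{\rho+j-1}+\mathfrak n^jK$. So Lemma 4.2 gives
$$\sum_{t\ge0}\ell(K/K_t)\le\rho\,\ell(K)+\sum_{j\ge1}\ell(\mathfrak n^jK)\le r_{n-1}\lambda_{n-2}+(n-1)^2\lambda_{n-1}.$$
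Summing $(**)$ over $t$ proves (2). ∎

**Proposition 4.4.** *For $n\ge3$ we have $r_n\le5\tau$, where*
$$\tau=\max\{r_{n-1}+\lambda_{n-2},\ (n-1)^2\lambda_{n-2}+r_{n-2}\lambda_{n-3}\}.$$

*Proof.* Let $M\in\mathcal C_n$, let $z$ be filter-regular, and let $H=H(M)$ and $H'=H(M/zM)$. By the formula for $\operatorname{reg}M$ in the set-up, it suffices to show that $H_t=0$ for $t\ge5\tau$.

Choose general linear forms $x,y$, and let $B=k[x,y,z]\subseteq S$. Proposition 4.3(2) applies to $M/zM$ and the span of $x,y$. Also $x\notin\mathfrak q_1+kz$ for every associated prime $\mathfrak q$ of $M$ of dimension at least $2$. So Proposition 4.3(1) applies to $M$ and to each of the forms $z$ and $x-cz$, $c\in k$.

Let $W^t$ be the $k$-dual of $H_t$. A form $g$ of degree $a$ maps $W^t$ to $W^{t-a}$, with kernel dual to $(H/gH)_t$. We use two facts.

(i) The forms $z$ and $x-cz$ are injective on $W^t$ for $t>\tau$.

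(ii) If $g\in B$ is a form of degree $a\ge1$ that is not divisible by $z$, then its kernel on any $W^t$ has dimension at most $a\tau$.

Fact (i) restates Proposition 4.3(1). For (ii), note that modulo $z$ the form $g$ is a product $x_1\cdots x_a$ of nonzero linear forms in $x,y$. An endomorphism of a module of finite length has kernel and cokernel of equal length, and $H/zH\subseteq H'$ by $(*)$. Hence
$$\begin{aligned}\dim_k(H/gH)_t&\le\ell(H/(g,z)H)=\ell(0:_{H/zH}g)\\&\le\ell(0:_{H'}g)=\ell(H'/gH')\le\sum_{i=1}^a\ell(H'/x_iH')\le a\tau.\end{aligned}$$

Suppose that $0\ne\xi\in W^t$ with $t\ge5\tau$. By Lemma 4.1(1),
$$\dim_kB_\tau>\tau^2/4\ge r_{n-1}\lambda_{n-2}\ge\lambda_{n-1}\ge\dim_kW^{t-\tau}.$$
So some nonzero form in $B_\tau$ annihilates $\xi$. Apply its irreducible factors to $\xi$ one at a time. This yields a nonzero $\eta\in W^s$, with $s>4\tau$, that is annihilated by an irreducible form $g$ of degree $a\le\tau$. By (i), $z$ does not divide $g$. By (ii),
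$$\dim_kB_{2\tau}\eta\le a\tau<\frac{a(4\tau-a+3)}2=\dim_k(B/gB)_{2\tau}.$$
So $\eta$ is also annihilated by a form $h\in B_{2\tau}$ that is prime to $g$.

For a suitable linear form $z'\in B$, the ring $B/(g,h,z')$ is an Artinian complete intersection of socle degree $a+2\tau-2<3\tau$. Put $V=B_{3\tau}\eta$ and $V'=B_{3\tau+1}\eta$. Then $V'=z'V$, so $\dim_kV'\le\dim_kV$. On the other hand, $V\subseteq W^{s-3\tau}$ and $s-3\tau>\tau$. By (i), $V$ contains $z^{3\tau}\eta\ne0$, and $z:V\to V'$ is injective, hence bijective. The endomorphism $z^{-1}x$ of $V$ has an eigenvalue $c$. Then $x-cz$ is not injective on $V$, which contradicts (i). ∎

Let $F_1=F_2=1,\ F_3=2,\dots$ be the Fibonacci numbers. Recall that $F_{n+1}\le\phi^n$.

**Theorem 4.5.** *Let $k$ be any field, let $n,d\ge2$, and let $I\subseteq k[x_1,\dots,x_n]$ be generated by polynomials of degrees at most $d$.*

1. *For $c\ge2$, $I$ has at most $(90d)^{F_{c+1}}$ associated primes of height at most $c$. In particular, it has at most $(90d)^{\phi^n}$ associated primes.*
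2. *If $I$ is homogeneous, then $\operatorname{reg}I\le(90d)^{F_{n-1}}$.*

*Proof.* Extending the field preserves regularity, and over each associated prime there lies an associated prime of the same height [13, Theorem 23.2]. Homogenizing the generators, as in the proof of Theorem 2.2, loses no associated primes and keeps their heights. The bound in terms of $c$ does not involve $n$. So we may assume that $k$ is algebraically closed and $I$ is homogeneous.

Define $R_1=d$, $R_2=3d$, $\Lambda_n=R_1\cdots R_n$, and $R_n=5n^2\Lambda_{n-2}$ for $n\ge3$. We show by induction that $r_n\le R_n$, and hence $\lambda_n\le\Lambda_n$ by Lemma 4.1(1). For $n\ge3$ we have $R_{n-1}\le(n-1)^2\Lambda_{n-2}$. This is immediate for $n=3$, and for $n\ge4$ it holds because $R_{n-2}\ge5$. So the number $\tau$ in Proposition 4.4 is at most $n^2\Lambda_{n-2}$, and $r_n\le R_n$.

Now $R_3=45d$, and for $n\ge4$,
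$$R_n=\frac{n^2}{(n-1)^2}R_{n-1}R_{n-2}\le2R_{n-1}R_{n-2}.$$
So $2R_n\le(90d)^{F_{n-1}}$ for $n\ge2$, which proves (2). By Lemma 4.1(3), the number of primes in (1) is at most
$$\Lambda_0+\dots+\Lambda_c\le2\Lambda_c\le(90d)^{1+F_1+\dots+F_{c-1}}=(90d)^{F_{c+1}}.\qquad∎$$

## 5. Powers of primes with doubly exponentially many associated primes

We now combine the constructions of Sections 1–3 and compare the outcome with Section 4.

**Theorem 5.1.** *Let $1<\beta<3^{1/3}$. There is an integer $n_0$, depending only on $\beta$, such that the following holds for every field $k$, every $n\ge n_0$ and every $d\ge2$.*

*There is a prime ideal $P\subseteq k[x_1,\dots,x_n]$, generated by forms of degrees $2$ and $d$, and a set of at least $d^{\beta^n}$ primes, each of which is an embedded prime of $P^e$ for all $e\ge2$. The quotient by $P$ is Cohen–Macaulay, and $P$ has height $O_\beta(\sqrt n)$.*

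*Conversely, the $e$th power of any ideal of $k[x_1,\dots,x_n]$ generated in degrees at most $d$ has at most $(90ed)^{\phi^n}$ associated primes.*

*Proof.* Choose $b$ with $3^{b/(3b+5)}>\beta$. Apply Theorem 2.2 with
$$r=\lfloor n/(3b+5)\rfloor,\qquad h=2,\qquad p=\lceil\sqrt{wr}\,\rceil.$$
It gives an ideal $I$ generated by $m\le2Cp$ forms of degree $d$. For large $n$, the number of its associated primes is at least
$$\tfrac12d^{3^{br}}-1\ge d^{3^{br}-2}\ge d^{\beta^n}.$$
Let $P$ be the prime that Theorem 3.1 attaches to $I$. It has height $5m+8=O_\beta(\sqrt n)$, and it uses at most $(3b+4)r+16Cp+15$ variables. This is at most $(3b+5)r\le n$ for large $n$. Both thresholds on $n$ depend only on $\beta$. Adjoining unused variables gives exactly $n$. The last statement follows from Theorem 4.5. ∎

**Corollary 5.2.** *Over any field, let $\mu(n,d)$ be either the largest number of associated primes, or the largest regularity, of a homogeneous ideal in $n$ variables generated in degrees at most $d$. For $1<\beta<3^{1/3}$, all sufficiently large $n$ and all $d\ge2$,*
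$$d^{\beta^n}\le\mu(n,d)\le(90d)^{\phi^n}.$$

*Proof.* The upper bounds are in Theorem 4.5. Choose $\beta<\beta'<3^{1/3}$, and take the ideal $I$ in the proof of Theorem 5.1 for $\beta'$. It has at least $d^{(\beta')^n}$ associated primes. By Lemma 4.1(3), this number is at most $(1+\operatorname{reg}I)^n$. So $\operatorname{reg}I\ge d^{(\beta')^n/n}-1\ge d^{\beta^n}$ for large $n$. ∎

**Corollary 5.3.** *Let $E(m,d)$ be the least Ananyan–Hochster bound on the number of associated primes. There is an absolute constant $c$ such that for all $d\ge2$ and $m\ge cd$,*
$$E(m,d)\ge2^{2^{(m/(cd))^d}}.$$

*Proof.* Use Theorem 2.2 with $b=1$ and $h=d$. Let $c=8Cw$ and $q=m/(cd)\ge1$. Take $p=\lfloor m/(Cd)\rfloor\ge4wq$ and $r=\lfloor p^d/w\rfloor\ge q^d+2$. The resulting ideal has at most $m$ generators and at least $2^{3^r-1}-1\ge2^{2^r}$ associated primes. ∎

**Remark 5.4.** Ananyan and Hochster conjecture [2, Conjecture 11.4] that the quotient by $m$ forms of degrees at most $d$ has projective dimension at most $C_dm^d$. The height of an associated prime is at most the projective dimension. So their conjecture, together with Theorem 4.5(1) and Corollary 5.3, would give $\log\log E(m,d)=\Theta(m^d)$ for each fixed $d\ge2$.

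**Remark 5.5.** By Theorem 5.1, the largest number of associated primes of the square of a prime generated in degrees at most $d$ is $d^{2^{\Theta(n)}}$. The supremum of the admissible $\beta$ lies in $[3^{1/3},\phi]$, and its exact value remains open. Our results also do not decide how many associated primes the original Mayr–Meyer ideals have.

## References

1. T. Ananyan and M. Hochster, Small subalgebras of polynomial rings and Stillman's conjecture, *J. Amer. Math. Soc.* **33** (2020), 291–309.
2. T. Ananyan and M. Hochster, Strength conditions, small subalgebras, and Stillman bounds in degree $\le4$, *Trans. Amer. Math. Soc.* **373** (2020), 4757–4806.
3. D. Bayer and D. Mumford, What can be computed in algebraic geometry?, arXiv:alg-geom/9304003.
4. W. Bruns and U. Vetter, *Determinantal Rings*, Lecture Notes in Math. 1327, Springer, 1988.
5. G. Caviglia and A. De Stefani, Linearly presented modules and bounds on the Castelnuovo–Mumford regularity of ideals, arXiv:2104.13129.
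6. G. Caviglia and E. Sbarra, Characteristic-free bounds for the Castelnuovo–Mumford regularity, *Compos. Math.* **141** (2005), 1365–1373.
7. D. Eisenbud, *Commutative Algebra with a View toward Algebraic Geometry*, Springer, 1995.
8. M. Green, Restrictions of linear series to hyperplanes, and some results of Macaulay and Gotzmann, in Lecture Notes in Math. 1389, Springer, 1989, 76–86.
9. M. Katzman, An example of an infinite set of associated primes of a local cohomology module, *J. Algebra* **252** (2002), 161–166.
10. J. Kim and I. Swanson, Many associated primes of powers of primes, arXiv:1803.05456.
11. J. Kollár, Sharp effective Nullstellensatz, *J. Amer. Math. Soc.* **1** (1988), 963–975.
12. Y. Liang, Upper bounds for regularity of radicals of ideals and arithmetic degrees, arXiv:2204.08565.
13. H. Matsumura, *Commutative Ring Theory*, Cambridge University Press, 1986.
14. E. Mayr and A. Meyer, The complexity of the word problems for commutative semigroups and polynomial ideals, *Adv. Math.* **46** (1982), 305–329.
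15. J. McCullough, A family of ideals with few generators in low degree and large projective dimension, arXiv:1005.3361.
16. J. McCullough, Prime ideals and three-generated ideals with large regularity, arXiv:2305.06532.
17. M. Paterson and L. Stockmeyer, On the number of nonscalar multiplications necessary to evaluate polynomials, *SIAM J. Comput.* **2** (1973), 60–66.
18. R. Rissner and I. Swanson, Fluctuations in depth and associated primes of powers of ideals, arXiv:2309.15083.
19. I. Swanson, On the embedded primes of the Mayr–Meyer ideals, *J. Algebra* **275** (2004), 143–190.
20. C. K. Yap, A new lower bound construction for commutative Thue systems with applications, *J. Symbolic Comput.* **12** (1991), 1–27.
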